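\documentclass[12pt]{amsart}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\MT}{\mathcal{MT}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\cone}{cone}

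\begin{document}

\title[Double Eisenstein integrals and mixed Tate periods]{Double Eisenstein integrals and mixed Tate periods over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Brown's proposal to construct the periods of cyclotomic mixed Tate motives from modular curves. We prove that, for every $N\geq 3$ and in every weight, all such periods of level $N$ and coradical depth at most two are linear combinations of iterated Eisenstein integrals for $\Gamma(N)$ of length at most two. For prime level, these include the weight two periods which, by a theorem of Goncharov, are absent from the motivic fundamental group of $\mathbb G_m\setminus\mu_N$. The proof attaches a mixed Tate motive to three Eisenstein classes and computes its symbol at the cusps.
\end{abstract}

\maketitle

\section{Introduction} \label{sec:1}

By a theorem of Brown, \cite{Brown:MTZ}, every period of a mixed Tate motive over $\Z$ is a $\Q[(2\pi i)^{\pm1}]$-linear combination of multiple zeta values. One may ask for a similar description over the cyclotomic field $k=\Q(\zeta)$, where $\zeta=e^{2\pi i/N}$. The natural category in this case is the category $\MT_N$ of mixed Tate motives over $k$ whose Kummer subquotients come from the numbers $1-\zeta^y$, \cite{DG}. If $N$ is a prime power, it is the category of all mixed Tate motives over $\Z[\zeta,1/N]$. The motivic fundamental groupoid of $\mathbb G_m\setminus\mu_N$ generates $\MT_N$ for $N=2,3,4,8$ by work of Deligne, \cite{Deligne:N}, and for all powers of $2$ and $3$ by work of Hirose, \cite{Hirose}. In general it does not. Goncharov, \cite{Goncharov:dihedral}, found that for a prime $N=p\geq5$ it misses a space of motivic periods of dimension $(p^2-1)/24$ already in weight two.

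In his ICM address, \cite{Brown:ICM}, Brown suggested that iterated integrals of modular forms for congruence subgroups might provide a better construction; see also the introduction of \cite{Brown:MMV}. He named two defects which such a construction should repair. One is the absence of the periods just mentioned. The other is the depth defect: a period of a twofold iterated extension of Tate motives need not be a combination of double zeta values. Both are first seen in coradical depth two, where we say that a motive has \emph{coradical depth at most $d$} if it has a filtration with $d+1$ semisimple graded pieces.

In this paper, we carry out Brown's proposal in coradical depth two, for all levels $N\geq3$ and all weights.

\begin{theorem}[see Theorem \ref{thm:main} below] \label{thm:intro1}
Let $N\geq3$. Every period of an object of $\MT_N$ of coradical depth at most two is a $\Q[(2\pi i)^{\pm1}]$-linear combination of iterated Eisenstein integrals for $\Gamma(N)$ of length at most two.
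\end{theorem}

The integrals are taken between cusps, and the Eisenstein series have rational constant terms; see Definition \ref{dfn:Z}. Note that the level does not have to be raised, and that the length does not exceed the depth. We do not treat coradical depth three and higher, where Brown's question remains open; see Remark \ref{rmk:higher}.

In depth one, the corresponding statement is essentially known. Huber and Kings, \cite{HuberKings}, following Harder and Anderson, constructed the extensions of Tate motives over $k$ from modular curves; see also Hopper, \cite{Hopper}. In level one, Brown, \cite{Brown:MMV,Brown:Ihara}, showed that double Eisenstein integrals give periods which double zeta values do not, and Saad, \cite{Saad}, expressed all multiple zeta values as iterated Eisenstein integrals. In another direction, Kupers, Rudenko and Sierra, \cite{KRS}, recently proved that all mixed Tate periods over a number field can be expressed by multiple polylogarithms. There the arguments range over the whole field, whereas Theorem \ref{thm:intro1} uses a single curve, with good reduction outside $N$.

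The difficulty is that double Eisenstein integrals are in general not periods of mixed Tate motives, because the cup product of two Eisenstein classes $e,e'$ has a cuspidal component. We remove this component by applying the residue theorem to the product with a third Eisenstein class $w$. The outcome is determined by two local invariants of such a class at a cusp $c$: a residue $\res_c\in\Q$, and a constant term $\lambda_c$, which is an extension of Tate motives over $k$.

\begin{theorem}[see Theorem \ref{thm:triple} below] \label{thm:intro2}
Let $e,e',w$ be Eisenstein classes of weights $a+2$, $b+2$ and $a+b+2$ which satisfy the local conditions of Definition \ref{dfn:admissible}. Then there is a motivic period of $\MT_N$ with symbol
\[
\sum_{c}\res_c(w)\,\lambda_c(e)\otimes\lambda_c(e')
\]
whose numerical value is a $\Q[(2\pi i)^{\pm1}]$-linear combination of iterated Eisenstein integrals for $\Gamma(N)$ of length at most two.
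\end{theorem}

We then show that these tensors, together with the symbols of products, span all possible symbols. When $a=b=0$, this comes down to the invertibility of a Stickelberger element. As a special case, we recover Goncharov's missing periods.

\begin{corollary}[see Corollary \ref{cor:weighttwo} below] \label{cor:intro3}
Let $p$ be an odd prime. Every period of a mixed Tate motive over $\Z[\mu_p,1/p]$ whose graded pieces are sums of $\Q(0)$, $\Q(1)$ and $\Q(2)$ is a $\Q[(2\pi i)^{\pm1}]$-linear combination of iterated Eisenstein integrals for $\Gamma(p)$ of length at most two.
\end{corollary}

Several ingredients of the proof have antecedents. Cup products of Eisenstein classes were introduced by Beilinson, \cite{Beilinson}, and their specialization at a cusp is central to the work of Fukaya and Kato, \cite{FukayaKato}. For $a=b=0$, our construction is a form of Goncharov's Chow dilogarithm of three functions on a curve, \cite{Goncharov:Chow}. The Stickelberger element is the one that occurs in the work of Coates--Sinnott on $K_2$, \cite{CoatesSinnott}, and of Kubert--Lang on modular units, \cite{KubertLang}.

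\subsection*{Contents}
Sections \ref{sec:2} and \ref{sec:3} recall what we need about mixed Tate periods and about motivic sheaves on the modular curve. Section \ref{sec:4} deals with depth one. Theorem \ref{thm:intro2} is proved in Section \ref{sec:5}, and Theorem \ref{thm:intro1} and Corollary \ref{cor:intro3} in Section \ref{sec:6}.

\section{Reminder on mixed Tate periods and Eisenstein integrals} \label{sec:2}

We fix $N\geq3$ and regard $k=\Q(\zeta)$ as a subfield of $\C$. All motives have rational coefficients.

\subsection{Motivic periods}

We refer to \cite{DG,Brown:Notes} for the facts in this subsection. In the category $\MT(k)$ of mixed Tate motives over $k$, one has $\Ext^1(\Q(0),\Q(r))=K_{2r-1}(k)\otimes\Q$ for $r\geq1$. For $0\neq y\in\Z/N$, let $[y]\in k^\times\otimes\Q$ be the class of $1-\zeta^y$, so that $[-y]=[y]$. Put
\[
E_1=\operatorname{Span}_\Q\{[y]:y\neq0\},\qquad E_r=K_{2r-1}(k)\otimes\Q\quad(r\geq2),\qquad E=\bigoplus_{r\geq1}E_r.
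\]
By Borel's theorem, \cite{Borel}, we have $\dim E_r=\varphi(N)/2$ for $r\geq2$. The category $\MT_N\subset\MT(k)$ consists of the objects for which every subquotient that is an extension of $\Q(r)$ by $\Q(r+1)$ has its class in $E_1$.

Let $H(M)$ denote the Hodge realization of $M\in\MT_N$, and let $\omega$ be the canonical fiber functor. The Hodge filtration splits the weight filtration and thereby identifies $\omega(M)\otimes\C$ with $H(M)_\C$. The \emph{periods} of $M$ are the numbers $\phi(v)$, with $\phi\in H(M)^\vee$ and $v\in\omega(M)$. The ring $\cP$ of motivic periods is spanned by the matrix coefficients $[M,\phi,v]$, and $\per:\cP\to\C$ sends $[M,\phi,v]$ to $\phi(v)$. We write $\mathbb L\in\cP$ for the motivic version of $2\pi i$.

There is a non-canonical isomorphism between $\cP$ and the shuffle algebra on $E$ with coefficients in $\Q[\mathbb L^{\pm1}]$. The subspace $C_d\cP$ spanned by words of length at most $d$ is canonical and contains the matrix coefficients of all objects of coradical depth at most $d$. The induced isomorphism
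\begin{equation} \label{eqn:symbol}
C_d\cP/C_{d-1}\cP\cong E^{\otimes d}\otimes\Q[\mathbb L^{\pm1}]
\end{equation}
is also canonical, and is called the \emph{symbol}. We need two of its properties.
\begin{itemize}
\item[(S1)] The product of two elements of $C_1\cP$ with symbols $\alpha,\beta\in E$ has symbol $\alpha\otimes\beta+\beta\otimes\alpha$.
\item[(S2)] Let $M$ have weight graded pieces $\Q(0)$, $\Q(r)^I$, $\Q(r+s)$, where $r,s\geq1$, with successive extension classes $(\alpha_i)\in E_r^I$ and $(\beta_i)\in E_s^I$. Let $v\in\omega(M)$ be the generator of the piece $\Q(0)$, and let $\phi$ be nonzero on $\Q(r+s)$. Then the symbol of $[M,\phi,v]$ is $\sum_i\alpha_i\otimes\beta_i$, up to a factor in $\Q^\times\mathbb L^{\Z}$.
\end{itemize}

\subsection{Iterated Eisenstein integrals}

For $a\geq0$, let $\operatorname{Eis}_a$ be the $\Q$-vector space of holomorphic Eisenstein series $f$ of weight $a+2$ for $\Gamma(N)$ such that $f|_{a+2}\gamma$ has rational constant term for all $\gamma\in\SL_2(\Z)$. Let $V_a\subset\Q[X,Y]$ be the space of homogeneous polynomials of degree $a$, with its usual right action of $\SL_2(\Z)$. Then
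\[
\underline f=f(\tau)(X-\tau Y)^a\,d\tau
\]
is a $\Gamma(N)$-equivariant one-form on the upper half-plane $\mathfrak H$, with values in $V_a\otimes\C$.

An iterated primitive of such forms is a polynomial in $\tau$ whose coefficients are power series in $q^{1/N}=e^{2\pi i\tau/N}$. Its regularized value at the unit tangent vector at $\infty$ is obtained by setting both $\tau$ and $q^{1/N}$ equal to zero; see \cite{Deligne:P1,Brown:MMV}. We denote this tangent vector simply by $\infty$, and call its $\SL_2(\Z)$-translates \emph{base points}.

\begin{definition} \label{dfn:Z}
Let $\cZ_d\subset\C$ be the $\Q[(2\pi i)^{\pm1}]$-span of the regularized iterated integrals
\[
\int_x^{x'}f_1(\tau_1)\tau_1^{j_1}d\tau_1\cdots f_m(\tau_m)\tau_m^{j_m}d\tau_m,
\]
where $0\leq m\leq d$, $f_i\in\operatorname{Eis}_{a_i}$, $0\leq j_i\leq a_i$, and $x,x'$ are base points.
\end{definition}

By the formula for the composition of paths, a product $\int_x^\infty\eta_1\cdot\int_\infty^{x'}\eta_2$ is a signed sum of three double integrals. Hence
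\begin{equation} \label{eqn:product}
\cZ_1\cdot\cZ_1\subset\cZ_2.
\end{equation}

\section{Eisenstein classes} \label{sec:3}

\subsection{Motivic sheaves near the cusps}

Let $S=Y(N)$ be the moduli scheme of elliptic curves with a basis $(P,Q)$ of the $N$-torsion. The Weil pairing makes $S$ a geometrically connected affine curve over $k$. We have $S(\C)=\Gamma(N)\backslash\mathfrak H$, with $(P,Q)=(\tau/N,1/N)$. All cusps are $k$-rational, and the set $C$ of cusps is the set of primitive vectors $\pm(u,v)\in(\Z/N)^2$. For each $c\in C$, we fix
\[
\gamma_c=\begin{pmatrix}u&u'\\v&v'\end{pmatrix}\in\SL_2(\Z),\qquad c=\gamma_c\infty,
\]
with $\gamma_\infty=1$. This identifies the universal elliptic curve near $c$ with the Tate curve over $k(\!(t_c)\!)$, where $t_c^N=q$. We also fix a rational function $\pi_c$ on $S$ with $\pi_c\equiv t_c\bmod t_c^2$.

Let $\DM(T)$ be the stable $\infty$-category of constructible \'etale motives over $T$. It has the six operations and, by Tubach, \cite{Tubach}, a realization in Saito's derived category of mixed Hodge modules, \cite{Saito}, which commutes with them. The category $\MT(k)$ is the heart of a $t$-structure on the subcategory of $\DM(k)$ generated by the $\Q(r)$. On this subcategory, the realization is $t$-exact and conservative. We write $\RG:\DM(S)\to\DM(k)$ for the direct image, and $H^i(S,\mathcal F)=\Hom(\Q[-i],\RG(\mathcal F))$ for motivic cohomology. The cohomology of the Hodge realization is denoted by $H^i_B$.

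Let $j$ be the inclusion of $S$ in its compactification, and $i_c$ the inclusion of the cusp $c$. Put $\partial_c=i_c^*j_*$, and let $\psi_c$ be the unipotent nearby cycles functor with respect to $\pi_c$. We use the following facts from \cite[Chapter 3]{Ayoub}. The functor $\psi_c:\DM(S)\to\DM(k)$ is exact and lax monoidal. It is obtained by applying $\partial_c$ after tensoring with the pullback along $\pi_c$ of the logarithm sheaf on $\mathbb G_m$. There are natural transformations $\RG\to\partial_c\to\psi_c$ and a fiber sequence
\begin{equation} \label{eqn:monodromy}
\partial_c\mathcal F\longrightarrow\psi_c\mathcal F\longrightarrow\psi_c\mathcal F(-1).
\end{equation}
If $\mathcal F$ realizes to an admissible variation of mixed Hodge structure with unipotent local monodromy, then $\psi_c\mathcal F$ realizes to its limit at $\partial/\partial t_c$, and the second arrow to the logarithm of the monodromy, up to sign.

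Let $\cV_1\in\DM(S)$ be the relative first homology motive of the universal elliptic curve, and let $\cV_a=\Sym^a\cV_1$. We identify the local system underlying any Tate twist of $\cV_a$ with $V_a$; this affects periods only by powers of $2\pi i$. The Hodge bundle $F^0\cV_a$ is spanned by $(X-\tau Y)^a$, and $F^1\cV_a=0$.

\begin{lemma} \label{lem:local}
For every cusp $c$, the following statements hold.
\begin{itemize}
\item[(i)] We have $\psi_c\cV_a=\Sym^a(\Q(0)\oplus\Q(1))=\bigoplus_{r=0}^a\Q(r)$, compatibly with the multiplication maps $\cV_a\otimes\cV_b\to\cV_{a+b}$.
\item[(ii)] We have $\partial_c\cV_a=\Q(a)\oplus\Q(-1)[-1]$. The map to $\psi_c\cV_a$ is the inclusion on the first summand and zero on the second.
\end{itemize}
\end{lemma}

\begin{proof}
The fiber powers of the universal curve have toroidal compactifications whose fibers over the cusps are unions of split toric varieties, \cite{Scholl}. Hence $\psi_c\cV_a$ lies in the subcategory generated by the Tate motives. Its realization shows that it belongs to $\MT(k)$, and that $\Sym^a\psi_c\cV_1\to\psi_c\cV_a$ is an isomorphism. The object $\psi_c\cV_1$ is the Kummer extension attached to the leading coefficient of $q=t_c^N$, and so it splits. This proves (i).

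The second arrow in \eqref{eqn:monodromy} is now a morphism between semisimple objects, with kernel $\Q(a)$ and cokernel $\Q(-1)$. This gives (ii).
\end{proof}

We make these identifications in the same way at all cusps, by means of the Tate curve. At $\infty$, the summand $\Q(r)$ is spanned by $X^{a-r}Y^r$. We denote the two components of $\RG(\cV_a)\to\partial_c\cV_a$, and their Tate twists, by
\[
\rho_c:\RG(\cV_a)\to\Q(a),\qquad\res_c:\RG(\cV_a)\to\Q(-1)[-1].
\]
Thus a class $e\in H^1(S,\cV_a(1))$ has a \emph{residue} and a \emph{constant term},
\[
\res_c(e)\in\Q,\qquad\lambda_c(e):=\rho_c\circ e\in\Ext^1(\Q(0),\Q(a+1)).
\]
By Lemma \ref{lem:local}.(ii), the image of $e$ in $\Ext^1(\Q(0),\psi_c\cV_a(1))$ is $\lambda_c(e)$, placed in the summand $\Q(a+1)$.

\subsection{Siegel units and Eisenstein symbols}

For $a=0$, we have $H^1(S,\Q(1))=\mathcal O(S)^\times\otimes\Q$. Here $\res_c$ is the order of vanishing, and $\lambda_c$ is the leading coefficient with respect to $t_c$. The Siegel units $g_x$, indexed by the nonzero row vectors $x\in(\Z/N)^2$, satisfy
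\begin{equation} \label{eqn:Siegel}
\res_c(g_x)=\frac N2B_2\Big(\Big\{\frac{z_1}{N}\Big\}\Big),\qquad
\lambda_c(g_x)=\begin{cases}[z_2],&\mbox{if }z_1=0,\\0,&\mbox{if }z_1\neq0,\end{cases}
\end{equation}
where $(z_1,z_2)=x\gamma_c$ and $B_2(t)=t^2-t+\frac16$. This is read off from their product expansions, \cite[Chapter 2]{KubertLang}.

For $a\geq1$, we use the following theorem from \cite[Section 3]{Beilinson}.

\begin{theorem}[Beilinson] \label{thm:Beilinson}
For $a\geq1$, the map $(\res_c)_c:H^1(S,\cV_a(1))\to\Q^C$ is surjective.
\end{theorem}

\begin{definition}
An \emph{Eisenstein class of weight $a+2$} is an element of $H^1(S,\cV_a(1))$ if $a\geq1$, and a $\Q$-linear combination of Siegel units if $a=0$.
\end{definition}

All constant terms of such a class lie in $E_{a+1}$.

\subsection{Hodge realization} \label{ssec:Hodge}

An Eisenstein class $e$ of weight $a+2$ realizes to an admissible variation $U_e$ which is an extension of $\Q(0)$ by $\cV_a(1)$. Since $F^0(\cV_a(1))=0$, there is a unique section $s_e$ of $F^0U_e$ lifting $1$. By Griffiths transversality and admissibility, $\nabla s_e=\underline{f_e}$ for a holomorphic modular form $f_e$ of weight $a+2$.

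The cohomology class of $\underline{f_e}$ is, up to sign, the Betti class of $e$, and is therefore rational. The decomposition into cuspidal and Eisenstein cohomology is defined over $\Q$, and no nonzero cusp form has a rational class. It follows that $f_e\in\operatorname{Eis}_a$. The constant term of $f_e|_{a+2}\gamma_c$ is a fixed nonzero rational multiple of $\res_c(e)$.

Over $\mathfrak H$, choose a rational flat section $s_e^B$ lifting $1$. Then
\begin{equation} \label{eqn:primitive}
s_e=s_e^B+P_e(\tau),\qquad P_e(\tau)=P_e(\infty)+\int_\infty^\tau\underline{f_e}.
\end{equation}
The class of $P_e(\infty)$ in $(V_a\otimes\C)/V_a$ is the extension class of the limit of $U_e$ at $\infty$. By Lemma \ref{lem:local}, we can therefore choose $s_e^B$ such that
\begin{equation} \label{eqn:constant}
P_e(\infty)=p_eY^a,
\end{equation}
where $p_e\in\C$ represents the Hodge realization of $\lambda_\infty(e)$ in $\C/\Q$. Since the monodromy of $U_e$ is rational, we have
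\begin{equation} \label{eqn:cocycle}
P_e(\gamma\tau)|_\gamma-P_e(\tau)\in V_a,\qquad\mbox{for all }\gamma\in\Gamma(N).
\end{equation}

Finally, we recall the standard description of the periods of relative cohomology; see \cite{SteenbrinkZucker}, \cite[\S15]{Deligne:P1} and \cite{Hain}. Let $\mathcal F$ be an admissible variation on $S(\C)$ with unipotent local monodromy, and let $H^1_B(S,C;\mathcal F)$ be the cohomology in degree zero of the cone of $\RG(\mathcal F)\to\bigoplus_c\psi_c\mathcal F$. This is the cohomology relative to the tangent vectors $\partial/\partial t_c$. Its dual is spanned by pairs consisting of a path in $\mathfrak H$ between two base points lying over these vectors, and a rational flat section $\ell$ of $\mathcal F^\vee$ over $\mathfrak H$. Its Hodge filtration is computed by the logarithmic de Rham complex of the canonical extension. In particular, a logarithmic one-form $\eta$ with values in $F^{-1}\mathcal F$ defines a class in $F^0H^1_B(S,C;\mathcal F)$. The value of this class on such a pair is the regularized integral of $\ell(\eta)$ along the path.

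\section{The case of depth one} \label{sec:4}

We need to know that every extension is a constant term, with some control on the residues. Let $C_0\subset C$ be the set of cusps $\pm(u,v)$ with $v\in(\Z/N)^\times$. The next proposition is a variant of the construction in \cite{HuberKings}. Its proof uses the real analytic Eisenstein series, in the form given in \cite{Brown:NonHol}.

\begin{proposition} \label{prop:constantterms}
Let $a\geq1$. The space $E_{a+1}$ is spanned by the constant terms $\lambda_\infty(e)$ of those Eisenstein classes $e$ of weight $a+2$ whose residues vanish outside $C_0$ and are not all zero.
\end{proposition}

\begin{proof}
Let $T$ be the space of classes whose residues vanish outside $C_0$. By Theorem \ref{thm:Beilinson}, it surjects onto $\Q^{C_0}$. In particular, it is spanned by classes with some nonzero residue, and it suffices to show that $\dim\lambda_\infty(T)\geq\varphi(N)/2$.

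The group $D=(\Z/N)^\times$ acts on $S$ and on the universal curve by $(P,Q)\mapsto(P,dQ)$, and induces the Galois action on $k$. It fixes the cusp $\infty$ and the parameter $t_\infty$, and we may assume that it fixes $\pi_\infty$. Hence $\lambda_\infty$ is $D$-equivariant. On the primitive vectors $(u,v)$, the group $D$ acts by scaling $v$. In particular, it preserves $T$.

Let $\chi$ be one of the $\varphi(N)/2$ Dirichlet characters modulo $N$ with $\chi(-1)=(-1)^a$, and put
\[
G_\chi(\tau)=\sum_{m,n\in\Z,\ m\neq0}\frac{\chi(m)}{(m\tau+n)^{a+2}}.
\]
If $\gamma\in\SL_2(\Z)$ has first column $(u,v)$, then the constant term of $G_\chi|_{a+2}\gamma$ is $2\chi(-v)L(\chi,a+2)$. This function of $(u,v)$ is supported on $C_0$ and is an eigenvector of $D$, and distinct $\chi$ give distinct characters of $D$. Therefore there is an eigenvector $e_\chi\in T\otimes\C$ with $f_{e_\chi}=G_\chi$. It remains to prove that $\lambda_\infty(e_\chi)\neq0$.

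For $e\in T$, put $R_e=P_e-\overline{P_e}$. By \eqref{eqn:cocycle}, this is a $\Gamma(N)$-equivariant primitive of $\underline{f_e}-\overline{\underline{f_e}}$. It is the only one, because $V_a$ has no nonzero invariants. As $\infty\notin C_0$, it tends exponentially fast to $(p_e-\overline{p_e})Y^a$ when $\tau\to i\infty$. The number $p_e-\overline{p_e}$ is a linear function of $\lambda_\infty(e)$. We extend $e\mapsto R_e$ by $\C$-linearity, and have to show that the limit of $R_{e_\chi}$ is nonzero.

Comparing constant terms, we see that conjugating the coefficients of $e_\chi$ gives a class with Eisenstein series $G_{\overline\chi}$. Thus $dR_{e_\chi}=\underline{G_\chi}-\overline{\underline{G_{\overline\chi}}}$. We claim that
\begin{equation} \label{eqn:realanalytic}
R_{e_\chi}=\frac{\tau-\overline\tau}{a+1}\sum_{m\neq0,\ n}\chi(m)\sum_{r+s=a}\frac{(X-\tau Y)^r(X-\overline\tau Y)^s}{(m\tau+n)^{r+1}(m\overline\tau+n)^{s+1}}.
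\end{equation}
The series converges absolutely and is equivariant. With $z=(X-\tau Y)/(m\tau+n)$, its term of index $(m,n)$ equals
\[
-\frac{\chi(m)}{a+1}\cdot\frac{z^{a+1}-\overline z^{\,a+1}}{mX+nY}.
\]
Since $dz=-(mX+nY)(m\tau+n)^{-2}d\tau$, the series has the required differential, and the claim follows.

Now put $\tau=iy$ and $(X,Y)=(\overline\tau,1)$ in \eqref{eqn:realanalytic}. Only the terms with $s=0$ remain, and we obtain
\[
\frac{2(-1)^a(2iy)^{a+1}}{a+1}\sum_{m\geq1}\chi(m)\sum_{n\in\Z}\frac1{(n+imy)^{a+1}(n-imy)}.
\]
By Poisson summation, the inner sum equals the corresponding integral $2\pi i/(2imy)^{a+1}$, up to an error which is exponentially small in $my$. The limit as $y\to\infty$ is therefore
\[
\frac{(-1)^a4\pi i}{a+1}L(\chi,a+1),
\]
which is nonzero because $a+1\geq2$.
\end{proof}

\begin{corollary} \label{cor:depthone}
We have $p_e\in\cZ_1$ for every Eisenstein class $e$, and $\per(C_1\cP)\subset\cZ_1$.
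\end{corollary}

\begin{proof}
Let $a\geq1$. Equations \eqref{eqn:primitive}--\eqref{eqn:cocycle}, for $\gamma=\left(\begin{smallmatrix}1&0\\N&1\end{smallmatrix}\right)$, give
\[
p_e\big((NX+Y)^a-Y^a\big)+\int_{\gamma^{-1}\infty}^\infty\underline{f_e}\in V_a.
\]
The coefficient of $X^a$ shows that $p_e\in\cZ_1$.

Let $a=0$. Modulo $\Q$, the number $p_e$ is a linear function of $\lambda_\infty(e)\in E_1$, so we may assume that $e=g_{(0,y)}$. By \eqref{eqn:Siegel}, this unit has constant term $[y]$ at $\infty$ and constant term zero at the cusp $0$. Hence $p_e\equiv\int_0^\infty\underline{f_e}$ modulo $\Q$.

By Proposition \ref{prop:constantterms} and \eqref{eqn:Siegel}, the classes $\lambda_\infty(e)$ span $E$. The second statement now follows from \eqref{eqn:symbol}.
\end{proof}

\section{The motive attached to three Eisenstein classes} \label{sec:5}

In this section, we fix $a,b\geq0$, put $n=a+b$, and let $e,e',w$ be Eisenstein classes of weights $a+2$, $b+2$ and $n+2$. We write $r_c=\res_c(w)$.

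\subsection{A reciprocity law}

The following lemma says that a suitable combination of the maps $\rho_c$ depends only on residues. It serves as a Manin--Drinfeld theorem in $\DM(k)$.

\begin{lemma} \label{lem:reciprocity}
There exist morphisms $\mu_c:\Q(-1)[-1]\to\Q(n)$ such that
\[
\sum_{c\in C}r_c\,\rho_c=\sum_{c\in C}\mu_c\circ\res_c
\]
in $\Hom(\RG(\cV_n),\Q(n))$. If $n=0$, one can take $\mu_c=\pm\lambda_c(w)$.
\end{lemma}

\begin{proof}
The Weil pairing induces a perfect pairing $\cV_n\otimes\cV_n\to\Q(n)$. Pairing with $w$ gives a morphism $\cV_n\to\Q(n+1)[1]$ in $\DM(S)$. Applying $\partial_c$ and taking the residue, we obtain
\begin{equation} \label{eqn:localpairing}
\Q(n)\oplus\Q(-1)[-1]=\partial_c\cV_n\longrightarrow\partial_c\Q(n+1)[1]\longrightarrow\Q(n).
\end{equation}
The first component of \eqref{eqn:localpairing} is a rational number, which can be computed in the Betti realization. There it is the pairing of the monodromy invariant vector with the residue of $w$. So it equals $h\,r_c$, with a constant $h\in\Q^\times$ which does not depend on $c$. Denote the second component by $-h\mu_c$.

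The sum of the maps $\res_c:\RG(\Q)\to\Q(-1)[-1]$ is zero, by the localization sequence and the trace map of the compactified curve. Hence the sum over $c$ of the composites of \eqref{eqn:localpairing} with $\RG(\cV_n)\to\partial_c\cV_n$ is zero. This is the stated identity.

If $n=0$, the summand $\Q(-1)[-1]$ is generated by the class of $\pi_c$, which has residue $1$ and constant term $0$. The second component of \eqref{eqn:localpairing} is then the tame symbol of $\pi_c$ and $w$, which is $\pm\lambda_c(w)$ in $k^\times\otimes\Q$, and $h=\pm1$.
\end{proof}

From now on, $\mu_c$ denotes the morphism constructed in this proof.

\subsection{Residues of the cup product}

Multiplication by $e'$ is a morphism $\cV_a(1)\to\cV_n(2)[1]$. Its fiber $\cW$ sits in a fiber sequence
\begin{equation} \label{eqn:W}
\cV_n(2)\longrightarrow\cW\longrightarrow\cV_a(1).
\end{equation}
The Hodge realization of $\cW$ is the pushout of $\cV_a(1)\otimes U_{e'}$ along the multiplication map $\cV_a(1)\otimes\cV_b(1)\to\cV_n(2)$. By Lemma \ref{lem:local}, we have
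\begin{equation} \label{eqn:psiW}
\psi_c\cW\cong\bigoplus_{r=0}^aL_{c,r}\ \oplus\ \bigoplus_{r=0}^{b-1}\Q(r+2),
\end{equation}
compatibly with \eqref{eqn:W}, where $L_{c,r}$ is the extension of $\Q(r+1)$ by $\Q(r+b+2)$ with class $\lambda_c(e')$.

The connecting morphism of \eqref{eqn:W} sends $e$ to the cup product $\pm\,e\cup e'\in H^2(S,\cV_n(2))$. The residues of this class lie in $\Ext^1(\Q(0),\Q(1))$.

\begin{lemma} \label{lem:tame}
We have $\res_c(e\cup e')=0$ in each of the following cases.
\begin{itemize}
\item[(i)] $a\geq1$ and $b\geq1$.
\item[(ii)] $a\geq1$, $b=0$, and $\res_c(e)=0$ or $\lambda_c(e')=0$.
\item[(iii)] $a=b=0$ and $\lambda_c(e)=\lambda_c(e')=0$.
\end{itemize}
\end{lemma}

\begin{proof}
In case (iii), the residue is the tame symbol $\pm(\res_c(e)\lambda_c(e')-\res_c(e')\lambda_c(e))$, which vanishes.

Let $a\geq1$. Up to sign, the residue is the image of $(\lambda_c(e),\res_c(e))$ under
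\[
\Q(a+1)\oplus\Q(0)[-1]=\partial_c\cV_a(1)\longrightarrow\partial_c\cV_n(2)[1]\longrightarrow\Q(1).
\]
The first component of this map is zero, since $a+1\neq1$. Therefore $\res_c(e\cup e')=\pm\res_c(e)\varepsilon_c$, where $\varepsilon_c$ is the class of the extension
\[
0\longrightarrow\Q(1)\longrightarrow\mathcal H^1(\partial_c\cW)\longrightarrow\Q(0)\longrightarrow0
\]
and $\mathcal H^1$ denotes the cohomology object in $\MT(k)$. By \eqref{eqn:monodromy}, the middle term is a quotient of $\psi_c\cW(-1)$, and hence of $\psi_c\cW(-1)$ modulo its part of weight at most $-4$. By \eqref{eqn:psiW}, the latter object is semisimple if $b\geq1$ or $\lambda_c(e')=0$. In these cases $\varepsilon_c=0$, which proves (i) and (ii).
\end{proof}

\subsection{The construction}

\begin{definition} \label{dfn:admissible}
The triple $(e,e',w)$ is \emph{admissible} if each of $e$ and $w$ has some nonzero residue, and if at every cusp $c$ we have $\res_c(e\cup e')=0$ or $\mu_c=0$.
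\end{definition}

\begin{theorem} \label{thm:triple}
If $(e,e',w)$ is admissible, then there exists $z\in C_2\cP$ with symbol
\[
\sum_{c\in C}\res_c(w)\,\lambda_c(e)\otimes\lambda_c(e')
\]
such that $\per(z)\in\cZ_2$.
\end{theorem}

\begin{proof}
\textit{Step 1: The motive.}
Let $L\in\MT(k)$ be the pushout of $\bigoplus_cL_{c,a}$ along the surjection $(r_c)_c:\Q(n+2)^C\to\Q(n+2)$. By \eqref{eqn:psiW}, it is a quotient of $\bigoplus_c\psi_c\cW$. Put
\[
A=\RG(\cV_n(2)),\qquad K=\RG(\cW),\qquad A'=\RG(\cV_a(1)),
\]
and let $s$ be the composite $K\to\bigoplus_c\psi_c\cW\to L$.

Let $C'$ be the set of cusps at which $\res_c(e\cup e')=0$, and let $A_0$ be the fiber of the residue map $A\to\Q(1)^{C'}[-1]$. By the definition of $C'$, the composite of $e:\Q[-1]\to A'$ with the connecting morphism $A'\to A[1]$ lifts to $A_0[1]$. Let $K_0$ be the fiber of such a lift. We obtain morphisms of fiber sequences
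\[
\begin{CD}
A_0@>>>K_0@>>>\Q[-1]\\
@VVV@VVV@VV{e}V\\
A@>>>K@>>>A'\\
@V{\sum r_c\rho_c}VV@VV{s}V@VV{(\rho_c)_c}V\\
\Q(n+2)@>>>L@>>>\Q(a+1)^C.
\end{CD}
\]
Since $\mu_c=0$ for $c\notin C'$, Lemma \ref{lem:reciprocity} shows that the composite in the left column is zero. A null-homotopy of it factors the morphism from the top row to the bottom row through the fiber sequence $0\to\Q[-1]\to\Q[-1]$. Thus there is a morphism $\xi:\Q[-1]\to L$ such that $K_0\to L$ is homotopic to $K_0\to\Q[-1]\xrightarrow{\xi}L$, and such that the image of $\xi$ in $\Ext^1(\Q(0),\Q(a+1)^C)$ is $(\lambda_c(e))_c$.

Define $M=\cone(\xi)$. This is an extension of $\Q(0)$ by $L$, and hence an object of $\MT(k)$. Its weight graded pieces are $\Q(0)$, $\Q(a+1)^C$ and $\Q(n+2)$, and its successive extension classes are $(\lambda_c(e))_c$ and $(r_c\lambda_c(e'))_c$. These lie in $E$, so $M\in\MT_N$. Let $v\in F^0H(M)_\C$ be the lift of $1$. By (S2), it suffices to find $\phi\in H(M)^\vee$, nonzero on $\Q(n+2)$, such that $\phi(v)\in\cZ_2$.
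\bigskip

\noindent
\textit{Step 2: Comparison with relative cohomology.}
Put
\[
H_0=H^0_B(\cone(K_0\to L)),\qquad H_1=H^0_B(\cone(K\to L)).
\]
Step 1 provides morphisms of mixed Hodge structures
\[
H(M)\xleftarrow{\ \beta\ }H_0\xrightarrow{\ \iota\ }H_1.
\]

We claim that $\beta$ is surjective. Its image contains $H(L)$, so we need the map $H^1_B(K_0)\to\Q(0)$ to be onto. The cokernel of this map embeds in $H^2_B(A_0)$. Since $S$ is an affine curve, we have $H^2_B(A)=0$. Therefore $H^2_B(A_0)$ is a quotient of $\Q(1)^{C'}$, and the cokernel vanishes for weight reasons.

Next, the kernel of $\iota$ is a quotient of $H^0_B(\cone(K_0\to K))$. The fiber sequence
\[
\Q(1)^{C'}[-1]\longrightarrow\cone(K_0\to K)\longrightarrow\cone(e)
\]
embeds this group in $H^0_B(\cone(e))$. The Betti class of $e$ is nonzero, because $e$ has a nonzero residue. Hence $H^0_B(\cone(e))=H^0_B(A')$, which is $0$ if $a\geq1$ and $\Q(1)$ if $a=0$. As $n+2\geq2$, it follows that $\beta(\ker\iota)\cap\Q(n+2)=0$.

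We can therefore choose $\phi\in H(M)^\vee$ which is nonzero on $\Q(n+2)$ and vanishes on $\beta(\ker\iota)$. Then $\phi\circ\beta=\phi_1\circ\iota$ for some $\phi_1\in H_1^\vee$. By strictness, $v$ lifts to an element $v_0\in F^0H_{0,\C}$, and $\phi(v)=\phi_1(\iota(v_0))$.

Finally, $H_1$ is a quotient of $H^1_B(S,C;\cW)$, because $L$ is a quotient of $\bigoplus_c\psi_c\cW$. Lift $\iota(v_0)$ to
\[
v_1\in F^0H^1_B(S,C;\cW)_\C.
\]
Then $\phi(v)$ is the value of a rational linear form at $v_1$. By the upper right square of the diagram, the image of $v_1$ in $H^1_B(S,\cV_a(1))_\C$ is the Betti class of $e$, up to sign.
\bigskip

\noindent
\textit{Step 3: The period.}
We have $F^0\cW=0$ and $F^{-1}(\cV_n(2))=0$. Hence $F^0$ vanishes on each $\psi_c\cW$ and on $H^1_B(S,\cV_n(2))$, and the map
\[
F^0H^1_B(S,C;\cW)_\C\longrightarrow H^1_B(S,\cV_a(1))_\C
\]
is injective. The image $\eta$ of $\underline{f_e}\otimes s_{e'}$ is a logarithmic one-form with values in $F^{-1}\cW$, and it projects to $\underline{f_e}$. So $v_1$ is the class of $\pm\eta$.

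Over $\mathfrak H$, the section $s_{e'}^B$ identifies the rational flat sections of $\cW$ with $V_a\oplus V_n$. By \eqref{eqn:primitive} and \eqref{eqn:constant}, in these coordinates
\[
\eta=\Big(\underline{f_e}\,,\ \ \underline{f_e}\cdot\Big(p_{e'}Y^b+\int_\infty^\tau\underline{f_{e'}}\Big)\Big).
\]
By Section \ref{ssec:Hodge}, the number $\phi(v)$ is a $\Q$-linear combination of coefficients of regularized integrals of $\eta$ between base points. We have $p_{e'}\in\cZ_1$ by Corollary \ref{cor:depthone}. Together with \eqref{eqn:product}, this shows that all these coefficients lie in $\cZ_2$.
\end{proof}

\section{Explicit triples} \label{sec:6}

Call a tensor in $E\otimes E$ \emph{modular} if it is the symbol of some $z\in C_2\cP$ with $\per(z)\in\cZ_2$. The modular tensors form a $\Q$-vector space. We now show that it is all of $E\otimes E$.

\subsection{Three Siegel units}

For $m\geq2$, consider the Stickelberger element
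\[
\theta_m=\sum_{u\in(\Z/m)^\times}B_2\Big(\Big\{\frac um\Big\}\Big)\sigma_u^{-1}\ \in\ \Q[(\Z/m)^\times/\pm1],
\]
where $\sigma_u$ denotes the class of $u$. The next lemma is classical; see \cite{KubertLang}.

\begin{lemma} \label{lem:Stickelberger}
The element $\theta_m$ is invertible.
\end{lemma}

\begin{proof}
Let $\chi$ be an even character modulo $m$, induced by the primitive character $\chi_0$. Then
\[
\overline\chi(\theta_m)=-\frac2m\,L(\chi_0,-1)\prod_{p\mid m}(1-\chi_0(p)p).
\]
The product does not vanish. By the functional equation, $L(\chi_0,-1)$ is a nonzero multiple of $L(\overline{\chi_0},2)\neq0$.
\end{proof}

\begin{proposition} \label{prop:weighttwo}
Every tensor in $E_1\otimes E_1$ is modular.
\end{proposition}

\begin{proof}
Let $y,y'\in\Z/N$ be nonzero, and let $m\geq2$ be the order of the subgroup which they generate. We take
\[
e=g_{(0,y)},\qquad e'=g_{(0,y')},\qquad w=g_{(N/m,0)}.
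\]
Since $B_2$ has no rational root, all residues of these units are nonzero.

Let $c=\pm(u,v)$ be a cusp. If $\mu_c=\pm\lambda_c(w)$ is nonzero, then $u\equiv0\bmod m$ by \eqref{eqn:Siegel}. In that case $v$ is a unit modulo $m$, so that $yv\neq0$ and $y'v\neq0$. Hence $\lambda_c(e)=\lambda_c(e')=0$, and Lemma \ref{lem:tame}.(iii) gives $\res_c(e\cup e')=0$. The triple is thus admissible.

We compute its symbol. The tensor $\lambda_c(e)\otimes\lambda_c(e')$ vanishes unless $yv=y'v=0$, that is, unless $v\equiv0\bmod m$. For such a cusp we have $uv'\equiv1\bmod m$, and \eqref{eqn:Siegel} gives
\[
\res_c(w)\,\lambda_c(e)\otimes\lambda_c(e')=\frac N2B_2\Big(\Big\{\frac um\Big\}\Big)\,[u^{-1}y]\otimes[u^{-1}y'],
\]
where the inverse is taken modulo $m$. Every primitive vector modulo $m$ has the same number of primitive lifts modulo $N$. The symbol is therefore a positive rational multiple of $\theta_m\cdot([y]\otimes[y'])$, where $(\Z/m)^\times/\pm1$ acts diagonally.

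By Theorem \ref{thm:triple}, this tensor is modular. The same applies to $(uy,uy')$ for each $u\in(\Z/m)^\times$, so that all the tensors $\sigma_u\theta_m\cdot([y]\otimes[y'])$ are modular. By Lemma \ref{lem:Stickelberger}, their span contains $[y]\otimes[y']$.
\end{proof}

\subsection{A worked example}

Let $N=5$. The space $E_1$ has the basis $[1],[2]$, so that $\bigwedge^2E_1$ has dimension one. Goncharov's defect $(5^2-1)/24$ also equals one: every tensor in $E_1\otimes E_1$ that comes from $\mathbb G_m\setminus\mu_5$ is symmetric.

Take $e=g_{(0,1)}$, $e'=g_{(0,2)}$ and $w=g_{(1,0)}$. Only the cusps $\pm(1,0)$ and $\pm(2,0)$ contribute. Since $B_2(1/5)=1/150$ and $B_2(2/5)=-11/150$, the symbol in Theorem \ref{thm:triple} is
\[
\frac1{60}\,[1]\otimes[2]-\frac{11}{60}\,[2]\otimes[1].
\]
This is not symmetric. The missing period of level five is thus supplied by the double integrals of $d\log g_{(0,1)}$ and $d\log g_{(0,2)}$, together with single integrals and their products.

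\subsection{All weights}

\begin{theorem} \label{thm:main}
For every $N\geq3$, we have $\per(C_2\cP)\subset\cZ_2$.
\end{theorem}

\begin{proof}
By \eqref{eqn:symbol} and Corollary \ref{cor:depthone}, it is enough to show that every tensor in $E_{a+1}\otimes E_{b+1}$ is modular, for all $a,b\geq0$. If $a+b\geq1$, we use Theorem \ref{thm:Beilinson} to choose a class $w$ of weight $a+b+2$ with residue $1$ at $\infty$ and residue $0$ at all other cusps. For an admissible triple $(e,e',w)$, Theorem \ref{thm:triple} then says that $\lambda_\infty(e)\otimes\lambda_\infty(e')$ is modular.
\bigskip

\noindent
\textit{Case 1: $a=b=0$.} This is Proposition \ref{prop:weighttwo}.
\bigskip

\noindent
\textit{Case 2: $a,b\geq1$.} Take $e$ and $e'$ as in Proposition \ref{prop:constantterms}. The triple is admissible by Lemma \ref{lem:tame}.(i), and the tensors $\lambda_\infty(e)\otimes\lambda_\infty(e')$ span $E_{a+1}\otimes E_{b+1}$.
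\bigskip

\noindent
\textit{Case 3: $a\geq1$, $b=0$.} Take $e$ as in Proposition \ref{prop:constantterms}, and $e'=g_{(0,y)}$. We have $\res_c(e)=0$ for $c\notin C_0$, and $\lambda_c(e')=0$ for $c\in C_0$ by \eqref{eqn:Siegel}. The triple is admissible by Lemma \ref{lem:tame}.(ii), and the tensors $\lambda_\infty(e)\otimes[y]$ span $E_{a+1}\otimes E_1$.
\bigskip

\noindent
\textit{Case 4: $a=0$, $b\geq1$.} By (S1), Corollary \ref{cor:depthone} and \eqref{eqn:product}, every tensor $\alpha\otimes\beta+\beta\otimes\alpha$ is modular. This reduces us to Case 3.
\end{proof}

\begin{corollary} \label{cor:weighttwo}
Let $N\geq3$ be a prime power. All periods of mixed Tate motives over $\Z[\mu_N,1/N]$ with at most three distinct weights lie in $\cZ_2$.
\end{corollary}

\begin{proof}
For a prime power $N$, the classes $[y]$ span $\Z[\mu_N,1/N]^\times\otimes\Q$, so these motives belong to $\MT_N$. The weight filtration shows that they have coradical depth at most two, and Theorem \ref{thm:main} applies.
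\end{proof}

\begin{remark} \label{rmk:higher}
Lemma \ref{lem:reciprocity} concerns the pure sheaf $\cV_n$. To repeat the construction in depth three, one would need a similar statement for an extension such as $\cW$, that is, a lift of $w$ to a class with coefficients in a twist of $\cW^\vee$. The obstruction to such a lift is again a cup product of two Eisenstein classes, and our argument does not control it.
\end{remark}

\end{document}
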